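\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,times}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pb}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\avg}{avg}

\title{Optimal evaluation complexity of large-scale\\ stochastic convex blackbox optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

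\begin{document}
\maketitle

\noindent{\bf Abstract:}
This work studies how many noisy function values are needed to minimize a convex $1$-Lipschitz function on the unit ball of $\R^n$ to accuracy $\epsilon$. An algorithm is given that needs $\widetilde{\mathcal O}(n^{5/2}\epsilon^{-2}+n^2\epsilon^{-3})$ evaluations. Together with a lower bound of Rajaraman and Han, the analysis determines the minimax complexity throughout the large-scale regime $n\ge\epsilon^{-2}$: up to logarithmic factors, it equals $\min\{n^2\epsilon^{-4},n^{5/2}\epsilon^{-2}\}$. The best earlier upper bound was $\min\{n^2\epsilon^{-4},n^{3}\epsilon^{-2}\}$. The algorithm uses the blackbox only to accept or reject random poll points. It learns the shape of a coarse level set, where evaluations are comparatively informative, and uses samples at that level to steer a Markov chain running at the target accuracy. The analysis rests on an entropy inequality that holds for every way of steering the chain from its past corrections.

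\bigskip
\noindent{\bf Keywords:} Blackbox optimization, Derivative-free optimization, Stochastic convex optimization, Minimax complexity, Stochastic processes.

\section{Introduction}

Derivative-free methods for noisy blackboxes are often analyzed by counting iterations. Dzahini~\cite{Dz} proved that a stochastic directional direct-search method finds an $\epsilon$-stationary point of a smooth function in $\mathcal O(\epsilon^{-2})$ expected iterations, as in the deterministic case~\cite{Vi}. Such a bound leaves the cost of the noise open. Each iteration averages a growing number of evaluations, and the dimension is hidden in the constants. A user pays for evaluations, and would like to know the least number with which any method can succeed.

The present work addresses this question for the convex problem
\begin{equation}\label{problem}
\min_{x\in\B} f(x)\quad\text{with}\quad f(x)=\E_\Theta[f_\Theta(x)],
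\end{equation}
where $\B$ is the Euclidean unit ball of $\R^n$, $f$ is convex and $1$-Lipschitz, and each call returns $f_\Theta(x)$ for a fresh copy of $\Theta$. The question goes back to Nemirovski and Yudin~\cite{NY}. Following their terminology, the problem is called \emph{large-scale} when $n\ge\epsilon^{-2}$. This is the regime in which the subgradient method is optimal when exact subgradients are available.

Two families of upper bounds are known. The one-point gradient method of Flaxman et al.~\cite{FKM} needs $\mathcal O(n^2\epsilon^{-4})$ evaluations. Methods with the optimal dependence $\epsilon^{-2}$ pay a higher power of $n$, which was reduced in a series of works~\cite{AFHKR,LG21,Ca} and stands at $\widetilde{\mathcal O}(n^3\epsilon^{-2})$, by Lattimore and Gy\"orgy~\cite{LG23} and Fokkema et al.~\cite{FHLM}. The corresponding regret rate was recently extended to adversarial losses~\cite{BJLR}. For a long time the best lower bound was $\Omega(n^2\epsilon^{-2})$, see~\cite{Sh}. Rajaraman and Han~\cite{RH} raised it to
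\begin{equation}\label{lower}
\Omega\big(\min\{n^2\epsilon^{-4},\,n^{5/2}\epsilon^{-2}\}\big).
\end{equation}
This matches~\cite{FKM} when $\epsilon\ge n^{-1/4}$. For smaller $\epsilon$ a polynomial gap remained. At $\epsilon=n^{-1/2}$, for instance, the bounds were $n^{7/2}$ and $n^4$.

The main result, Theorem~\ref{main}, is that $\widetilde{\mathcal O}(n^{5/2}\epsilon^{-2}+n^2\epsilon^{-3})$ evaluations suffice. Hence \eqref{lower} is the true complexity in the entire large-scale regime, up to logarithmic factors. The bound $n^3\epsilon^{-2}$ is improved whenever $\epsilon\gg 1/n$.

The method learns the shape of the level set at a height $s\gg\epsilon$, at cost $n^3/s^2$. It then polls on a copy of that shape shrunk by $\epsilon/s$, aiming at a cost of $n^2s^2/\epsilon^4$. This is the tradeoff that Rajaraman and Han identify, and attain, for their own hard instances. For a general function there is an obstacle. Even a well-positioned level set may have long thin spikes, and the minimizer may lie at the tip of one. A stochastic gradient method would pay for the diameter of the set, whereas only its Gaussian width is small. The main new step, in Section~\ref{sec3}, makes the expensive evaluations pay for the width alone. The dependence on the diameter is moved to cheap evaluations at height $s$.

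Several ingredients have earlier sources. The chain being steered is the proximal sampler of Lee et al.~\cite{LST}. Poisson rejection from noisy queries appears in Chen et al.~\cite{CCDR}, and replicating latent variables to raise a density to a power appears in~\cite{DGR}. The steering combines Gaussian smoothing of a dual potential~\cite{ALST}, anytime online-to-batch averaging~\cite{Cu} and dyadic estimation of gradient differences~\cite{AFKT}. The existence of the positions used here is the non-symmetric $MM^*$ estimate of Bizeul and Klartag~\cite{BK}, sharpened in~\cite{Bi,PP}. Section~\ref{sec41} constructs such a position directly from noisy values. Like~\cite{PP}, it works with a Gaussian measure localized to the body.

Section~\ref{sec2} describes the polls and the algorithm. Section~\ref{sec3} studies a general controlled sampling process. Section~\ref{ExpSect4} verifies its assumptions and derives the complexity bound. A discussion of what remains open closes the manuscript.

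\section{The method and its random polls}\label{sec2}

\begin{assumption}\label{A1}
The function $f:\B\to\R$ is convex and $1$-Lipschitz. Calls are independent, and $\E\exp(r(f_\Theta(x)-f(x)))\le e^{r^2/2}$ for all $r\in\R$ and $x\in\B$.
\end{assumption}

Fix a minimizer $x^*$, let $f^*=f(x^*)$ and $\epsilon\in(0,1)$, and put $L=\lceil C_0\log(2n/\epsilon)\rceil$ for a sufficiently large absolute constant $C_0$. The letter $C$ denotes absolute constants that do not depend on $C_0$, so $L$ may be assumed larger than any of them. A quantity is \emph{polynomial} if it is at most $(Ln/\epsilon)^C$, and is then at most $e^{L/4}$. An event is \emph{negligible} if its probability is at most a polynomial times $e^{-L}$.

Throughout, $G$ and its decorated versions are independent standard Gaussian vectors, $|\cdot|$ is the Euclidean norm, $\|\cdot\|$ is the operator norm, and $[X]_q=(\E|X|^q)^{1/q}$. For a convex body $K$ with $0$ in its interior, $g_K(x)=\inf\{r>0:x\in rK\}$ is its gauge and $h_K(\theta)=\max_{x\in K}\ip{\theta}{x}$ is its support function. The quadratic Wasserstein distance is $\mathsf W_2$. The following facts are classical.

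\begin{proposition}\label{facts}
\begin{itemize}
\item[(a)] If $\phi$ is convex and $MM^\top\preceq M'M'^\top$, then $\E\phi(MG)\le\E\phi(M'G)$. If $S\ge0$ is sublinear, then $S(x)\le3|x|\,\E S(G)$ and $\pb(S(G)>(1+3r)\E S(G))\le e^{-r^2/2}$.
\item[(b)] {\rm\cite{Pi}} If $R$ is a smooth Lipschitz map into a finite-dimensional space and $\phi$ is convex, then $\E\phi(R(G)-\E R(G))\le\E\phi(\frac\pi2\sum_iG_i'\,\partial_iR(G))$.
\item[(c)] {\rm\cite{Tr}} For symmetric $n\times n$ matrices $M_i$ and $q\ge1+\log n$, $[\,\|\sum_iG_iM_i\|\,]_q\le C\sqrt q\,\|\sum_iM_i^2\|^{1/2}$.
\item[(d)] {\rm\cite{BGL}} Let $\nu_y$ have density proportional to $e^{-\phi(x)-|x-y|^2/(2v)}$, with $\phi$ convex and possibly infinite. Then $\Var_{\nu_y}\psi\le v\,\E_{\nu_y}|\nabla\psi|^2$, centered $1$-Lipschitz functions are sub-Gaussian under $\nu_y$ with variance proxy $v$, and $\mathsf W_2(\nu_y,\nu_{y'})\le|y-y'|$.
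\item[(e)] {\rm\cite{Ta}} $\mathsf W_2^2(\nu,\cN(0,vI))\le2v\KL(\nu\,\|\,\cN(0,vI))$ for every law $\nu$.
\item[(f)] If $\phi\ge0$ has a $b$-Lipschitz gradient, then $|\nabla\phi|^2\le2b\phi$ and $\phi(x+h)\le2\phi(x)+b|h|^2$.
\end{itemize}
\end{proposition}
The last claim of (d) follows by combining the transport and logarithmic Sobolev inequalities of $\nu_y$.

\subsection{Polls and probabilistic estimates}\label{sec21}

Let $u=(f-f^*)/(2L)$ on $\B$ and $u=+\infty$ elsewhere. On $\B$, this function is $1$-Lipschitz with values in $[0,1]$. The constructions below may be carried out in any affine coordinates.

The method starts with one evaluation $a=f_\Theta(0)$. To \emph{toss a coin} at a feasible point $z$, it evaluates $f_\Theta(z)-a$, clips the result to $[-L,L]$, and, calling the clipped value $r$, declares heads with probability $\frac12+\frac r{2L}$. Outside a negligible event, $|f-a|\le L/2$ on $\B$. The probability of heads is then within $e^{-L}$ of
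\[
p(z)=\tfrac12+\tfrac{f(z)-a}{2L}\in[0,1].
\]
Until the proof of Theorem~\ref{main}, it is taken to be exactly $p(z)$.

A \emph{poll of size $\delta$ at $x$} draws $Z$ from $\cN(x,\delta^2I)$ conditioned on being feasible, which costs no evaluation. It then tosses a Poisson$(1)$ number of coins at $Z$. If none shows heads, it returns $Z$, and otherwise it starts again. A trial is accepted with probability $e^{-p(Z)}\ge e^{-1}$. Hence the output has density proportional to $e^{-u(z)-|z-x|^2/(2\delta^2)}$, and the poll uses at most $CL$ evaluations outside a negligible event.

For an integer $m\ge1$ and $\delta,v>0$, define
\[
V(x)=-m\log\E e^{-u(x+\delta G)},\qquad F(y)=-\log\E e^{-V(y+\sqrt vG)}.
\]
Let $\pi_{y,v}$ be the law with density proportional to $e^{-V(x)-|x-y|^2/(2v)}$, and let $\mu(y)$ be its mean. Both $V$ and $F$ are smooth and nonnegative. Differentiation and Proposition~\ref{facts}(d) give $0\preceq\nabla^2V\preceq m\delta^{-2}I$ and
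\begin{equation}\label{deriv}
\nabla F(y)=\frac{y-\mu(y)}v,\qquad \nabla\mu(y)=\frac{\Cov(\pi_{y,v})}v,\qquad 0\preceq\nabla^2F\preceq\frac Iv.
\end{equation}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] $\E_{\pi_{y,v}}V\le F(y)\le V(y)+\frac n2\log(1+vm\delta^{-2})$.
\item[(ii)] The output $Z$ of a poll at $x$ satisfies $\E u(Z)\le V(x)/m$.
\item[(iii)] If $V(x)\le mr$ with $r\le1/4$, then $u(x)\le4r$.
\end{itemize}
\end{lemma}
\begin{proof}
The identity $F(y)=\E_{\pi_{y,v}}V+\KL(\pi_{y,v}\|\cN(y,vI))$ gives the first inequality, and its analogue for $V/m$ gives (ii). For the upper bound in (i), insert $V(y+h)\le V(y)+\ip{\nabla V(y)}h+m|h|^2/(2\delta^2)$ in the definition of $F$. By symmetry, deleting the linear term can only decrease the Gaussian integral.

For (iii), the convex set $\{u<u(x)\}$ does not contain $x$, so it has $\cN(x,\delta^2I)$-measure at most $1/2$. Thus $e^{-r}\le\frac12(1+e^{-u(x)})$, and $u(x)\le-\log(1-2r)\le4r$.
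\end{proof}

Polls yield almost exact samples from $\pi_{y,v}$.

\begin{lemma}\label{sampler}
Let $\eta=(1+vm\delta^{-2})^{-1}$. With $m\lceil L/\eta\rceil$ polls, one can draw a point whose law is within total variation distance $e^{-L}\sqrt{(2F(y)+n)/\eta}$ of $\pi_{y,v}$.
\end{lemma}
\begin{proof}
Start at $x=y$ and repeat the following $k=\lceil L/\eta\rceil$ times. Make $m$ polls at $x$, let $\bar Z$ be the mean of their outputs, and set
\[
x\gets(1-\eta)\bar Z+\eta y+\sqrt{\eta v}\,G.
\]
This is the Gibbs sampler for the density proportional to
\[
e^{-|x-y|^2/(2v)}\prod_{i=1}^me^{-u(z_i)-|z_i-x|^2/(2\delta^2)},
\]
whose $x$-marginal is $\pi_{y,v}$. By Proposition~\ref{facts}(d), polls at $x$ and $x'$ can be coupled at expected distance at most $|x-x'|$. Each step therefore contracts the expected distance to a stationary copy by $1-\eta$. By \eqref{deriv} and Proposition~\ref{facts}(f), the initial expected distance is at most $\sqrt{v(2F(y)+n)}$. At the last step, use that Gaussians with covariance $\eta vI$ and means at distance $d$ are within total variation distance $d/\sqrt{\eta v}$.
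\end{proof}

Until the proof of Theorem~\ref{main}, these samples are also taken to be exact.

\subsection{Frames and the two-level algorithm}

\begin{definition}
A \emph{frame} is a triple $(c,A,s)$ with $c\in\R^n$, $A$ invertible and $s\in(0,1]$. In its coordinates, $x$ stands for the point $c+Ax$. Let $K=\{u\le s\}$ in these coordinates. The frame is \emph{$\omega$-valid} if $0$ is interior to $K$ and
\[
[g_K(G)]_L\le L^2,\qquad \E h_K(G)\le\omega .
\]
\end{definition}

The first condition says that polls fit inside $K$. The second bounds the Gaussian width of $K$, and implies $K\subset3\omega\B$ by Proposition~\ref{facts}(a). Given a frame and $\gamma\in(0,1/2]$, write $V^\gamma$ and $\pi^\gamma_{y,v}$ for the objects of Section~\ref{sec21}, in frame coordinates, with
\[
m=\lceil n/(\gamma s)\rceil,\qquad\delta=\gamma/(3L^2).
\]
The quantities $1/\gamma$, $1/s$, $v$ and $1/v$ will always be polynomial. Hence the last term in Lemma~\ref{basic}(i) is at most $Ln$. By Lemma~\ref{sampler}, the number of polls for one sample of $\pi^\gamma_{y,v}$ is at most
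\begin{equation}\label{cost}
L^C\Big(\frac n{\gamma s}+\frac{vn^2}{\gamma^4s^2}\Big).
\end{equation}

\begin{lemma}\label{levels}
In an $\omega$-valid frame, the following hold.
\begin{itemize}
\item[(i)] $V^\gamma((1-\gamma)x^*)\le3n$, and $V^\gamma(z/2)\le2n/\gamma$ for all $z\in K$.
\item[(ii)] If $V^\gamma(x_0)\le n/(16\gamma)$, then $0$ is interior to $K_1=\{u\le s/2\}-x_0$, and $g_{K_1}(x-x_0)\le\max\{1,16\gamma V^\gamma(x)/n\}$ for all $x$.
\end{itemize}
\end{lemma}
\begin{proof}
By Markov's inequality, $\delta G\in\gamma K$ with probability at least $1-3^{-L}$. On that event, convexity gives $u((1-\gamma)x^*+\delta G)\le\gamma s$ and $u(z/2+\delta G)\le s$. The two values in (i) are thus at most $m\gamma s+1$ and $ms+1$.

By Lemma~\ref{basic}(iii), $\{V^\gamma\le n/(8\gamma)\}\subset\{u\le s/2\}$. The former set contains a neighborhood of $x_0$. By convexity, it also contains $x_0+(x-x_0)/r$ for $r=\max\{1,16\gamma V^\gamma(x)/n\}$.
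\end{proof}

The steering uses two kinds of \emph{coarse draws}. Let $b=s^{-2}$. Each draw uses a fresh $\xi=\sqrt{\varsigma}\,G$, where $\varsigma$ is an independent exponential variable of mean one.
\begin{itemize}
\item $P$ is a sample of $\pi^{L^{-6}}_{b\xi,\,b}$.
\item $P(\theta,\theta')=X'-X$, where, given $\xi$, the points $X$ and $X'$ are independent samples of $\pi^{L^{-6}}_{b(\theta+\xi),\,b}$ and $\pi^{L^{-6}}_{b(\theta'+\xi),\,b}$.
\end{itemize}
For an integer $t\ge0$, let $t_j=2^j\lfloor t/2^j\rfloor$. For $t\ge1$, let $\ell(t)$ be the largest power of two dividing $t$, and let $t^-=t-\ell(t)$.

\begin{algo}\label{algo}
Samples and polls are taken in the coordinates of the current frame.
\begin{description}
\item[{[0] Initialization.}] Set $(c,A,s)=(0,I/\sqrt n,1)$. If $\epsilon\ge n^{-1/4}$, go to [3]. Otherwise set $s^\circ=\max\{\epsilon n^{1/4},\sqrt\epsilon\}$, $\omega=L^4n$ and $T=L^8n$.

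\item[{[1] Shape.}] While $s>s^\circ/2$, perform the following round. Set $y_0=0$. For $t=0,\dots,T-1$, draw $G_t$ and two conditionally independent samples $X_t,X_t'$ of $\pi^{L^{-2}}_{y_t+G_t/L,\,1}$, and let $y_{t+1}$ be the projection of $y_t-\frac14(y_t-X_t)$ onto $3\omega\B$. Then set
\[
\hat\mu=\frac1T\sum_tX_t,\qquad\hat\Sigma=\frac1{2T}\sum_t(X_t-X_t')(X_t-X_t')^\top,
\]
\[
(c,A,s)\gets\big(c+\tfrac1{20}A\hat\mu,\ \tfrac34A(I+\hat\Sigma),\ \tfrac{39}{40}s\big).
\]

\item[{[2] Thickening.}] Set $(c,A,s)\gets\big((1-\frac s2)c,\ \frac14(AA^\top+\frac{s^2}nI)^{1/2},\ 2s\big)$.

\item[{[3] Descent.}] Let $b=s^{-2}$, and let $N=2^J$ be the least power of two with $N\ge8Lb$. Set $v=1/N$, $\alpha=Lv/8$, $\gamma=\epsilon/(sL^8)$, $\beta=2(1-\gamma)$ and $y=0$. Perform $L$ epochs of the following form. Set $Y_0=y+\sqrt vG$ and $W_0=0$. For $t=0,\dots,N-1$, compute from fresh coarse draws
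\begin{equation}\label{control}
\begin{aligned}
\hat p_0&=\text{mean of $L^2N$ draws of }P&&(t=0),\\
\hat p_t&=\hat p_{t^-}+\text{mean of $L^2\ell(t)$ draws of }P(W_{t^-},W_t)&&(t\ge1),\\
a_t&=\beta\Big(2\hat p_t-\frac1J\sum_{j=1}^J\hat p_{t_j}\Big),
\end{aligned}
\end{equation}
and update
\begin{equation}\label{process}
\begin{gathered}
Y_t'=(1-\alpha)Y_t+\alpha a_t,\qquad X_t\sim\pi^\gamma_{Y_t',\,v},\qquad\Delta_t=X_t-Y_t',\\
Y_{t+1}=X_t+\sqrt v\,G_t,\qquad W_{t+1}=W_t+\Delta_t.
\end{gathered}
\end{equation}
End the epoch by replacing $y$ with a uniformly chosen one of $Y_0,\dots,Y_{N-1}$.

\item[{[4] Termination.}] Draw $X\sim\pi^\gamma_{y,v}$ and return the output of a poll of size $\gamma/(3L^2)$ at $X$.
\end{description}
\end{algo}

\section{A controlled sampling process}\label{sec3}

This section studies one epoch of \eqref{control}--\eqref{process} with a fixed starting point $y$. Here $V\ge0$ may be any smooth convex function with bounded Hessian and $\int e^{-V}<\infty$. The function $F$ and the laws $\pi_{y,v}$ are defined from $V$ as before. Let $\pi$ and $\nu$ be the laws with densities proportional to $e^{-V}$ and $e^{-F}$, so that $\nu=\pi*\cN(0,vI)$.

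The control $a_t$ depends on the corrections $\Delta_0,\dots,\Delta_{t-1}$ and on independent random seeds, one for each time up to $t$. Let $\cH_t$ be the $\sigma$-field generated by these variables. The positions $X_t,Y_t$ and the noises $G_t$ are deliberately left out of it. Define
\[
\cE_t=\E\KL\big(\mathrm{law}(Y_t\,|\,\cH_t)\,\|\,\nu\big),\qquad
\kappa_t=\E\KL\big(\mathrm{law}(\Delta_t\,|\,\cH_t)\,\|\,\cN(0,vI)\big).
\]
For the uncontrolled chain in equilibrium, past corrections are independent Gaussians that reveal nothing about the current position, much as in Burke's theorem for queues. The next lemma is a quantitative version of this fact for arbitrary controls.

\begin{lemma}\label{entropy}
Let $\alpha\in(0,1/2]$, and let each $a_t$ be square integrable and $\cH_t$-measurable. Then for every $z'\in\R^n$,
\[
\cE_{t+1}+\kappa_t+\alpha\,\E F(Y_t)\le\cE_t+\alpha(F(z')+2n)+\frac\alpha v\,\E\ip{z'-a_t}{\Delta_t}.
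\]
\end{lemma}
\begin{proof}
Work conditionally on $\cH_t$. The law of $Y_t$ has a bounded density and a finite second moment, hence a finite differential entropy. The entropy of $Y_t'$ is smaller by $-n\log(1-\alpha)\le2\alpha n$. By convexity,
\begin{align*}
F(Y_t')&\le F((1-\alpha)Y_t+\alpha z')+\alpha\ip{\nabla F(Y_t')}{a_t-z'}\\
&\le(1-\alpha)F(Y_t)+\alpha F(z')+\alpha\ip{\nabla F(Y_t')}{a_t-z'}.
\end{align*}
By \eqref{deriv}, the conditional mean of $\Delta_t$ given $Y_t'$ is $-v\nabla F(Y_t')$. Relative entropy with respect to $\nu$ equals the mean of $F$ minus the entropy, up to a constant. Therefore
\begin{equation}\label{shift}
\KL(Y_t'\|\nu)\le\KL(Y_t\|\nu)-\alpha\E F(Y_t)+\alpha(F(z')+2n)+\frac\alpha v\E\ip{z'-a_t}{\Delta_t}.
\end{equation}

If $(X,\Delta)\sim\pi\otimes\cN(0,vI)$, then $X-\Delta\sim\nu$, and the law of $X$ given $X-\Delta=y'$ is $\pi_{y',v}$. The pair $(X_t,\Delta_t)$ has the same conditional law given $X_t-\Delta_t=Y_t'$. Applying the chain rule in two orders gives
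\begin{align*}
\KL(Y_t'\|\nu)&=\KL\big((X_t,\Delta_t)\,\|\,\pi\otimes\cN(0,vI)\big)\\
&=\KL\big(\Delta_t\|\cN(0,vI)\big)+\E\KL\big(\mathrm{law}(X_t|\Delta_t)\,\|\,\pi\big).
\end{align*}
By data processing, the last term is at least $\E\KL(\mathrm{law}(Y_{t+1}|\Delta_t)\|\nu)$. Conditioning further on the independent seed of time $t+1$ changes nothing. Combine this with \eqref{shift} and take expectations.
\end{proof}

It remains to choose controls that make the last term of Lemma~\ref{entropy} small in total. The terms $\kappa_t$ on the left are available to pay for errors. For a differentiable $\Psi$, write
\[
D(\theta',\theta)=\Psi(\theta')-\Psi(\theta)-\ip{\nabla\Psi(\theta)}{\theta'-\theta}.
\]

\begin{assumption}\label{A2}
There exist $z\in\R^n$, $b\ge1$ and a convex $\Psi:\R^n\to[0,\infty)$ with $b$-Lipschitz gradient such that, for all $\theta,\theta'$ and $r>0$:
\begin{itemize}
\item[(i)] $\E\Psi(\theta+\sqrt rG)\le e^r\Psi(\theta)$;
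\item[(ii)] $\E P=z+\nabla\Psi(0)$ and $\E|P-z|^2\le4b\Psi(0)$;
\item[(iii)] $\E P(\theta,\theta')=\nabla\Psi(\theta')-\nabla\Psi(\theta)$ and $\E|P(\theta,\theta')|^2\le2bD(\theta',\theta)+2\Psi(\theta)+2\Psi(\theta')$.
\end{itemize}
Moreover $N=2^J\ge8Lb$, $J\le L$, $v=1/N$, $\alpha=Lv/8$ and $\beta\in[1,2]$.
\end{assumption}

Under this assumption, all vectors in \eqref{control}--\eqref{process} are square integrable, by induction on $t$. Lemma~\ref{entropy} then shows that all $\cE_t$ and $\kappa_t$ are finite. Put $\psi_t=\E\Psi(W_t)$.

\begin{lemma}\label{hedge}
Under Assumption~\ref{A2}, for every $\tau\in\{0,\dots,N\}$,
\[
\sum_{t<\tau}\E\ip{z-a_t/\beta}{\Delta_t}\le2\Psi(0)-\psi_\tau+28v\sum_{t<\tau}\psi_t+\frac2L\sum_{t<\tau}\kappa_t.
\]
\end{lemma}
\begin{proof}
Let $p_t=z+\nabla\Psi(W_t)$ and $q_t=2p_t-\frac1J\sum_{j=1}^Jp_{t_j}$. Define
\[
\cB_j=\sum_{1\le i\le\tau/2^j}D(W_{i2^j},W_{(i-1)2^j}),\qquad\cB=\sum_{j=0}^J\cB_j.
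\]

\emph{Step 1 (Exact controls).} Sum the definition of $D$ over consecutive blocks of length $2^j$, and drop the nonnegative term of the last incomplete block. This gives
\[
\sum_{t<\tau}\ip{\nabla\Psi(W_{t_j})}{\Delta_t}\le\Psi(W_\tau)-\Psi(0)-\cB_j,
\]
with equality for $j=0$. Consequently
\begin{equation}\label{h1}
\sum_{t<\tau}\ip{z-q_t}{\Delta_t}\le\Psi(0)-\Psi(W_\tau)+3\cB_0-\frac{\cB}J.
\end{equation}

\emph{Step 2 (The finest scale).} Given $\cH_t$, use Proposition~\ref{facts}(e) to write $\Delta_t=\sqrt vG+d_t$, where $G$ is conditionally standard Gaussian and $\E|d_t|^2\le2v\kappa_t$. Proposition~\ref{facts}(f), applied to $D(\cdot,W_t)$, gives
\[
D(W_{t+1},W_t)\le2D(W_t+\sqrt vG,W_t)+b|d_t|^2.
\]
By Assumption~\ref{A2}(i), $\E D(W_t+\sqrt vG,W_t)\le(e^v-1)\psi_t\le2v\psi_t$. Since $bv\le1/(8L)$,
\begin{equation}\label{h2}
3\,\E\cB_0\le12v\sum_{t<\tau}\psi_t+\frac3{4L}\sum_{t<\tau}\kappa_t.
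\end{equation}

\emph{Step 3 (Estimation errors).} Let $e_i$ be the sample mean computed at time $i$ in \eqref{control}, minus its conditional expectation. These vectors are martingale differences. The error $r_t=a_t/\beta-q_t$ is a combination of the $e_i$ with $i\in\{t_0,\dots,t_J\}$, with deterministic coefficients in $[1,2]$. An index $i\ge1$ occurs only for $i\le t<i+\ell(i)$, and the index $0$ occurs at most $N$ times. These multiplicities cancel against the sample sizes, so
\begin{align*}
\sum_{t<\tau}\E|r_t|^2&\le\frac4{L^2}\Big(4b\Psi(0)+\sum_{1\le i<\tau}\big(2b\,\E D(W_i,W_{i^-})+2\psi_i+2\psi_{i^-}\big)\Big)\\
&\le\frac4{L^2}\Big(4b\Psi(0)+2b\,\E\cB+4J\sum_{t<\tau}\psi_t\Big).
\end{align*}
The second line uses that the $D(W_i,W_{i^-})$ are distinct terms of $\cB$, and that each index equals $i^-$ for at most $J$ values of $i$.

The vector $r_t$ is $\cH_t$-measurable, so
\[
|\E\ip{r_t}{\Delta_t}|=|\E\ip{r_t}{d_t}|\le Lv\,\E|r_t|^2+\frac{\kappa_t}{2L}.
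\]
With $J\le L$ and $bv\le1/(8L)$, this yields
\begin{equation}\label{h3}
\sum_{t<\tau}|\E\ip{r_t}{\Delta_t}|\le\Psi(0)+\frac{\E\cB}J+16v\sum_{t<\tau}\psi_t+\frac1{2L}\sum_{t<\tau}\kappa_t.
\end{equation}
Taking expectations in \eqref{h1} and using \eqref{h2} and \eqref{h3} proves the lemma.
\end{proof}

The delayed terms $\hat p_{t_j}$ are subtracted in \eqref{control} in order to create the term $-\cB/J$ in \eqref{h1}. It pays for the sampling variance at all time scales.

\begin{theorem}\label{epoch}
Under Assumption~\ref{A2},
\[
\frac1N\sum_{t<N}\E F(Y_t)+\frac4L\sum_{t<N}\kappa_t\le C\Big(\frac{\cE_0}L+F(\beta z)+n+\Psi(0)\Big).
\]
\end{theorem}
\begin{proof}
Let $\lambda=\beta\alpha/v\le L/4$ and $\Gamma=\cE_0+\frac L8(F(\beta z)+2n)+2\lambda\Psi(0)$. Sum Lemma~\ref{entropy} over $t<\tau$ with $z'=\beta z$, use $\cE_\tau\ge0$, and apply Lemma~\ref{hedge}. This gives
\[
\lambda\psi_\tau+\frac12\sum_{t<\tau}\kappa_t+\alpha\sum_{t<\tau}\E F(Y_t)\le R_\tau:=\Gamma+28v\sum_{t<\tau}\lambda\psi_t.
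\]
In particular $\lambda\psi_\tau\le R_\tau$. Hence $R_{\tau+1}\le(1+28v)R_\tau$ and $R_N\le e^{28}\Gamma$. Take $\tau=N$ and divide by $\alpha N=L/8$.
\end{proof}

\section{Convergence rate analysis}\label{ExpSect4}

This section shows that Algorithm~\ref{algo} maintains a valid frame, and that a valid frame implies Assumption~\ref{A2} with $\Psi(0)=\widetilde{\mathcal O}(n)$.

\subsection{Analysis of the frames}\label{sec41}

The first lemma says that the mean of $\pi_{y,1}$ responds almost linearly to a small Gaussian perturbation of $y$, in every gauge.

\begin{lemma}\label{linear}
Let $v=1$, let $y_0,\dots,y_{T-1}$ be fixed, and let $\avg$ denote the average over $t$. Put
\[
M(G)=\avg\mu(y_t+G/L),\qquad\Sigma(h)=\avg\Cov(\pi_{y_t+h,1}),
\]
\[
\bar\mu=\E M(G),\qquad\bar\Sigma=\E\Sigma(G/L),\qquad R(G)=L(M(G)-\bar\mu)-\bar\Sigma G.
\]
Then $[S(\pm R(G))]_q\le\frac1{100}[S(G)]_q$ for every sublinear $S\ge0$ and $1\le q\le L$.
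\end{lemma}
\begin{proof}
Let $\zeta$ be a centered sample of $\pi_{y,1}$, let $e$ be a unit vector, and let $Q=\E[\ip\zeta e\zeta\zeta^\top]$. Since $\Cov\zeta\preceq I$, the Cauchy--Schwarz and Poincar\'e inequalities give, in Frobenius norm,
\[
\|Q\|_{\rm F}^2=\E[\ip\zeta e\,\zeta^\top Q\zeta]\le\Var(\zeta^\top Q\zeta)^{1/2}\le2(\E|Q\zeta|^2)^{1/2}\le2\|Q\|_{\rm F}.
\]
The derivatives of the covariance with respect to $y$ are the third central moments. After averaging over $t$, the bound $\|Q\|_{\rm F}\le2$ therefore gives $\sum_i(\partial_i\Sigma)^2\preceq4I$ everywhere. Proposition~\ref{facts}(b) and (c) then give
\[
[\,\|\Sigma(G/L)-\bar\Sigma\|\,]_L\le C/\sqrt L.
\]
The map $R$ is centered, and its Jacobian is $\Sigma(G/L)-\bar\Sigma$ by \eqref{deriv}. Apply Proposition~\ref{facts}(b) to $\pm R$, and then (a) conditionally on $G$:
\[
[S(\pm R(G))]_q\le\tfrac\pi2\big[S((\Sigma(G/L)-\bar\Sigma)G')\big]_q\le\frac C{\sqrt L}[S(G')]_q.\qedhere
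\]
\end{proof}

\begin{lemma}\label{round}
Let $\omega=L^4n$. Outside a negligible event, a round of Step~{\rm[1]} maps an $\omega$-valid frame to an $\omega$-valid frame.
\end{lemma}
\begin{proof}
Work in the old coordinates, with $V=V^{L^{-2}}$ and $v=1$. Use the notation of Lemma~\ref{linear} for the realized points $y_t$.

\emph{Step 1 (The iterates).} Let $\tilde F(y)=\E F(y+G/L)$. This function is convex, has a $1$-Lipschitz gradient, and satisfies $F\le\tilde F\le F+n$. By \eqref{deriv}, $y_t-X_t=\nabla\tilde F(y_t)-\zeta_t$ with $\zeta_t=X_t-\E[X_t|y_t]$. The map $\mu$ is $1$-Lipschitz. By Proposition~\ref{facts}(d), both $\zeta_t$ and $X_t-X_t'$ are therefore conditionally centered and sub-Gaussian with variance proxy $2$. Apply the martingale Hoeffding and Bernstein inequalities, with a union bound over a $\frac14$-net of the sphere. Outside a negligible event,
\begin{equation}\label{conc}
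\max_t|\zeta_t|^2\le CLn,\qquad
|\avg\zeta_t|+\frac{|\avg\ip{\zeta_t}{y_t}|}{\omega}+\|\hat\Sigma-\bar\Sigma\|\le C\sqrt{\frac{Ln}T}=CL^{-7/2}.
\end{equation}
Assume \eqref{conc} from now on. For $|z|\le3\omega$, the usual telescoping of $|y_t-z|^2$ gives
\[
\avg\ip{y_t-X_t}{y_t-z}\le\frac{2|z|^2}T+\frac18\avg|y_t-X_t|^2.
\]
Since $|\nabla\tilde F|^2\le2\tilde F$ and $T=\omega^2/n$, it follows that
\[
\avg\ip{\nabla\tilde F(y_t)}{y_t-z}\le\tfrac12\avg\tilde F(y_t)+CLn.
\]
For $z=(1-L^{-2})x^*\in K$, Lemmas~\ref{basic} and~\ref{levels} give $\tilde F(z)\le CLn$. By convexity,
\begin{equation}\label{regret}
\avg\tilde F(y_t)\le CLn,\qquad\sup_{|z|\le3\omega}\avg\ip{\nabla\tilde F(y_t)}{y_t-z}\le CLn.
\end{equation}
In the remaining steps, expectations are over a fresh $G$ only.

\emph{Step 2 (The gauge).} Jensen's inequality, Lemma~\ref{basic}(i), Proposition~\ref{facts}(f) and \eqref{regret} give
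\[
V(M(G))\le\avg F(y_t+G/L)\le CLn+|G|^2/L^2.
\]
Hence $V(\bar\mu)\le CLn\le L^2n/16$. With $K_1=\{u\le s/2\}-\bar\mu$, Lemma~\ref{levels}(ii) yields $[g_{K_1}(M(G)-\bar\mu)]_L\le2$.

The vector $\hat\mu-\bar\mu=\avg\zeta_t$ lies in $K$, because $g_K\le3L^2|\cdot|$. By convexity of $u$,
\[
K':=\{u\le\tfrac{39}{40}s\}-\tfrac1{20}\hat\mu\ \supset\ \tfrac1{20}(K_1+\bar\mu-\hat\mu)+\tfrac{19}{20}K\ \supset\ \tfrac1{20}K_1+\tfrac9{10}K.
\]
Thus $0$ is interior to $K'$, $g_{K'}\le\frac{10}9g_K$ and $g_{K'}\le20g_{K_1}$. Decompose
\[
(I+\hat\Sigma)G=\big(G+(\hat\Sigma-\bar\Sigma)G-R(G)\big)+L(M(G)-\bar\mu).
\]
By Lemma~\ref{linear}, \eqref{conc} and Proposition~\ref{facts}(a),
\[
[g_{K'}((I+\hat\Sigma)G)]_L\le\tfrac{10}9\cdot1.02\,L^2+40L\le\tfrac43L^2.
\]
This is the first validity condition for the new frame.

\emph{Step 3 (The width).} Let $H=I-\bar\Sigma$, so that $0\preceq H\preceq I$. Let $d(G)=\avg\nabla F(y_t+G/L)$ and $\bar d=\E d(G)=\avg\nabla\tilde F(y_t)$. By \eqref{deriv},
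\begin{equation}\label{HG}
HG=L(d(G)-\bar d)+R(G).
\end{equation}
For $z\in K$, convexity and $F\ge0$ give
\[
\ip{d(G)}{z/2}\le F(z/2)+\avg\ip{\nabla F(y_t+G/L)}{y_t+G/L}.
\]
Here $F(z/2)\le3L^2n$ by Lemmas~\ref{basic} and~\ref{levels}. Take the supremum over $z$, and then the expectation, using Gaussian integration by parts:
\[
\tfrac12\E h_K(d(G))\le3L^2n+n+\avg\ip{\nabla\tilde F(y_t)}{y_t}.
\]
By \eqref{regret}, $\avg\ip{\nabla\tilde F(y_t)}{y_t}+\frac12h_K(-\bar d)\le CLn$. Adding the two inequalities shows that $\E h_K(d(G)-\bar d)\le CL^2n$. Then \eqref{HG} and Lemma~\ref{linear} give
\[
\E h_K(HG)\le CL^3n+\omega/100\le\omega/50.
\]
Now $(I+\bar\Sigma)^{-1}=\frac12I+\frac12H(I+\bar\Sigma)^{-1}$. Since $\bar\Sigma,\hat\Sigma\succeq0$, one also has $\|(I+\bar\Sigma)^{-1}\|\le1$ and $\|(I+\hat\Sigma)^{-1}-(I+\bar\Sigma)^{-1}\|\le\frac1{100}$. The set $K'$ lies in a translate of $K$. By Proposition~\ref{facts}(a), the width in the new frame is therefore at most
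\[
\tfrac43\E h_K((I+\hat\Sigma)^{-1}G)\le\tfrac43\Big(\frac\omega2+\frac\omega{100}+\frac\omega{100}\Big)\le\omega.\qedhere
\]
\end{proof}

\begin{proposition}\label{frame}
Outside a negligible event, the frame used in Step~{\rm[3]} is $8L^4n$-valid, and in its coordinates the feasible set lies in $(16\sqrt n/s)\B$. If $\epsilon<n^{-1/4}$, then $s\in[s^\circ/2,s^\circ]$ and Step~{\rm[1]} uses at most $L^Cn^3/s^2$ polls.
\end{proposition}
\begin{proof}
In the initial frame, $K=\sqrt n\B$. This frame is $n$-valid, which settles the case $\epsilon\ge n^{-1/4}$. Otherwise Step~[1] has at most $L$ rounds. By Lemma~\ref{round} it ends with an $L^4n$-valid frame $(c,A,s)$. Each round draws $2T$ samples, so \eqref{cost} bounds the number of polls.

Let $(c',A',2s)$ be the thickened frame, and work in the original coordinates. Since $u$ is $1$-Lipschitz on $\B$,
\[
\{u\le2s\}-c'\ \supset\ (1-\tfrac s2)(\{u\le s\}-c)+\tfrac s2\B.
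\]
The vector $A'G$ has the law of $\frac14(AG+sG'/\sqrt n)$. The gauge of the latter with respect to the left-hand set is at most $\frac12(g_K(G)+|G'|/\sqrt n)$, which gives the first validity condition.

Next, $\{u\le2s\}-x^*\subset2(\{u\le s\}-x^*)$ and $(A'A'^\top)^{-1}\preceq16(AA^\top)^{-1}$. Hence the width grows by a factor of at most $8$. Finally, $\|A'^{-1}\|\le4\sqrt n/s$ and $\B$ has diameter $2$. The feasible set therefore has radius at most $16\sqrt n/(2s)$ in the new coordinates.
\end{proof}

\subsection{Analysis of the stochastic process generated by the descent}

In this subsection the frame is fixed and has the properties stated in Proposition~\ref{frame}.

\begin{lemma}\label{potential}
Assumption~\ref{A2} holds with $z=x^*/2$, $b=s^{-2}$ and $\Psi(0)\le4L^6n$.
\end{lemma}
\begin{proof}
The conditions on the parameters hold by construction. Let $U=V^{L^{-6}}$ and
\[
\Phi(\theta)=\log\E\exp\big(\ip\theta{\sqrt bG}-U(\sqrt bG)\big).
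\]
The gradient and Hessian of $\Phi$ at $\theta$ are the mean and covariance of $\pi^{L^{-6}}_{b\theta,b}$. In particular $0\preceq\nabla^2\Phi\preceq bI$. Shifting the Gaussian by $z$ and arguing as in Lemma~\ref{basic}(i) gives
\[
\Phi(\theta)\ge\ip\theta z-\frac{|z|^2}{2b}-U(z)-Ln\ge\ip\theta z-3L^6n.
\]
The last step uses $|z|^2\le64nb$ and Lemma~\ref{levels}(i). Define
\[
\Psi_0(\theta)=\Phi(\theta)-\ip\theta z+3L^6n\ge0,\qquad\Psi(\theta)=\E\Psi_0(\theta+\xi).
\]

Since the variance $\varsigma$ of $\xi$ is exponentially distributed,
\[
\E\Psi(\theta+\sqrt rG)=e^r\int_r^\infty e^{-w}\,\E\Psi_0(\theta+\sqrt wG)\,dw\le e^r\Psi(\theta).
\]
This is (i). Letting $r\searrow0$ also gives $\tr\nabla^2\Psi\le2\Psi$.

The means in (ii) and (iii) are immediate. For the second moments, condition on $\xi$ and apply Proposition~\ref{facts}(f) to $\Psi_0$ and to its Bregman divergence:
\begin{align*}
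\E|P-z|^2&=\E|\nabla\Psi_0(\xi)|^2+\tr\nabla^2\Psi(0)\le(2b+2)\Psi(0),\\
\E|P(\theta,\theta')|^2&=\E|\nabla\Psi_0(\theta'+\xi)-\nabla\Psi_0(\theta+\xi)|^2+\tr\nabla^2\Psi(\theta)+\tr\nabla^2\Psi(\theta')\\
&\le2bD(\theta',\theta)+2\Psi(\theta)+2\Psi(\theta').
\end{align*}

It remains to bound $\Psi(0)=\E\Phi(\xi)+3L^6n$, which is where the width enters. Let $S(\theta)=h_K(\theta)+h_K(-\theta)$. Lemma~\ref{levels}, with $x_0=(1-L^{-6})x^*\in K$, gives for all $x$
\[
\ip\theta x\le S(\theta)\Big(2+\frac{16\,U(x)}{L^6n}\Big).
\]
Hence $\Phi(\theta)\le\sup_x(\ip\theta x-U(x))\le2S(\theta)$ whenever $S(\theta)\le L^6n/16$. Since $\E S(G)\le16L^4n$ and $\pb(\varsigma>L)=e^{-L}$, Proposition~\ref{facts}(a) gives $S(\xi)\le CL^5n$ with probability at least $1-2e^{-L}$. On the remaining event, use $\Phi(\xi)\le b|\xi|^2/2$ and the Cauchy--Schwarz inequality. Altogether,
\[
\E\Phi(\xi)\le CL^5n+Cbn\,e^{-L/2}\le L^6n.\qedhere
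\]
\end{proof}

\begin{proposition}\label{descent}
The point $Z$ returned in Step~{\rm[4]} satisfies $\E f(Z)-f^*\le\epsilon/2$. Steps~{\rm[3]} and~{\rm[4]} use at most $L^C(n^2s^2\epsilon^{-4}+n^2s^{-6})$ polls.
\end{proposition}
\begin{proof}
Let $V=V^\gamma$ with $\gamma=\epsilon/(sL^8)$. Since $\beta z=(1-\gamma)x^*$, Lemmas~\ref{basic} and~\ref{levels} give $F(\beta z)\le CLn$ and $F(0)\le2n/\gamma+Ln$. Because $m\ge1$ and $u\ge0$,
\[
\int e^{-F}=\int e^{-V}\le\int e^{-u}\le(32\sqrt n/s)^n.
\]
An epoch started at $y$ therefore has
\[
\cE_0=\E F(y+\sqrt vG)-\frac n2\log(2\pi ev)+\log\int e^{-F}\le F(y)+CLn.
\]
By Theorem~\ref{epoch} and Lemma~\ref{potential}, its output $y^+$ satisfies
\[
\E[F(y^+)\,|\,y]\le\frac CLF(y)+CL^6n\le\frac12F(y)+CL^6n.
\]
After $L$ epochs, $\E F(y)\le CL^6n$. Lemma~\ref{basic}(i) and (ii) then give
\[
\E f(Z)-f^*=2L\,\E u(Z)\le\frac{CL^7n}m\le CL^7\gamma s=\frac{C\epsilon}L\le\frac\epsilon2.
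\]

An epoch draws $N\le16L/s^2$ samples of $\pi^\gamma$ with $v=1/N$. By \eqref{cost}, they cost at most $L^C(ns^{-2}\epsilon^{-1}+n^2s^2\epsilon^{-4})$ polls. The second term dominates because $s\ge\sqrt\epsilon/2$. Since $\sum_{1\le t<N}\ell(t)\le JN$, an epoch also makes at most $L^CN$ coarse draws. Each costs at most $L^Cbn^2/s^2$ polls, for a total of $L^Cn^2s^{-6}$.
\end{proof}

\subsection{Complexity result and optimality}

\begin{theorem}\label{main}
Let Assumption~\ref{A1} hold and let $\epsilon\in(0,1)$. Implement Algorithm~\ref{algo} with the polls and the sampler of Section~\ref{sec21}, and make it return the origin if a poll exceeds $CL$ evaluations, for a suitable $C$. Then its output $\hat x\in\B$ satisfies $\E f(\hat x)-f^*\le\epsilon$, and the number of evaluations is always at most
\[
L^C\min\Big\{\frac{n^2}{\epsilon^4},\ \frac{n^{5/2}}{\epsilon^2}+\frac{n^2}{\epsilon^3}\Big\},\qquad L=\mathcal O(\log(2n/\epsilon)).
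\]
\end{theorem}
\begin{proof}
The number of polls is deterministic. If $\epsilon\ge n^{-1/4}$, then $s=1$ and Proposition~\ref{descent} bounds it by $L^Cn^2\epsilon^{-4}$, which is the smaller term in the minimum. Otherwise $s$ is within a factor $2$ of $\max\{\epsilon n^{1/4},\sqrt\epsilon\}$. Propositions~\ref{frame} and~\ref{descent} then bound it by
\[
L^C\Big(\frac{n^3}{s^2}+\frac{n^2s^2}{\epsilon^4}+\frac{n^2}{s^6}\Big)\le L^{C+1}\Big(\frac{n^{5/2}}{\epsilon^2}+\frac{n^2}{\epsilon^3}\Big).
\]
In this case the last parenthesis is at most $2n^2\epsilon^{-4}$.

With exact coins and exact samples, the two propositions give an expected error of at most $\epsilon/2$, apart from the negligible event that some frame is invalid. It remains to couple the implementation with this ideal process. There are polynomially many coin tosses and polls. The errors in the coins and the truncation of the polls therefore matter only on a negligible event.

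For the sampler, Lemma~\ref{sampler} shows that it suffices to bound $\E F(y)$ by a polynomial for each requested center $y$ in the ideal process, while the frames are valid. Since $F(y)\le2F(0)+|y|^2/v$ and $F(0)$ is polynomial by Lemmas~\ref{basic} and~\ref{levels}, a polynomial bound on $\E|y|^2$ is enough. This is clear in Step~[1]. In Step~[3], Theorem~\ref{epoch} bounds the expectation of $\sum_t\kappa_t$ by a polynomial in every epoch, and $\E|\Delta_t|^2\le2vn+4v\kappa_t$ by Proposition~\ref{facts}(e). This bounds the second moments of $W_t$ and of the coarse centers. Assumption~\ref{A2} then bounds those of $a_t$. Finally,
\[
|Y_t'|\le|Y_t|+|a_t|,\qquad|Y_{t+1}|\le|Y_t'|+|\Delta_t|+|G_t|,
\]
which bounds all the remaining centers.

The two processes can thus be coupled to agree outside a negligible event. Since $f-f^*\le2$ on $\B$, the negligible events add at most $\epsilon/2$ to the expected error.
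\end{proof}

Let $N^\star(n,\epsilon)$ be the least budget with which some randomized algorithm achieves expected error at most $\epsilon$ on every convex $1$-Lipschitz $f:\B\to\R$, when the noise is additive, independent and standard Gaussian. Rajaraman and Han~\cite[Theorem~1.1]{RH} prove that there are absolute constants $c_1,\epsilon_0,n_0>0$ such that
\[
N^\star(n,\epsilon)\ge c_1\min\{n^2\epsilon^{-4},n^{5/2}\epsilon^{-2}\}\quad\text{for all }n\ge n_0\text{ and }\epsilon\le\epsilon_0.
\]
When $n\ge\epsilon^{-2}$, one has $n^2\epsilon^{-3}\le n^{5/2}\epsilon^{-2}$. Theorem~\ref{main} therefore gives the following.

\begin{corollary}
For all $\epsilon\le\epsilon_0$ and $n\ge\max\{n_0,\epsilon^{-2}\}$,
\[
c_1\min\Big\{\frac{n^2}{\epsilon^4},\frac{n^{5/2}}{\epsilon^2}\Big\}\le N^\star(n,\epsilon)\le L^C\min\Big\{\frac{n^2}{\epsilon^4},\frac{n^{5/2}}{\epsilon^2}\Big\}.
\]
\end{corollary}

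\section*{Discussion}

The number of noisy evaluations needed for Problem~\eqref{problem} is now known, up to logarithmic factors, whenever $n\ge\epsilon^{-2}$. The rate changes at $\epsilon=n^{-1/4}$. Above this threshold, isotropic exploration is optimal. Below it, learning the shape of a level set pays off, provided that the level is about $n^{1/4}$ times the target accuracy.

The result does not settle the range $\epsilon\ll n^{-1/2}$. There the term $n^2\epsilon^{-3}$ dominates, and for $\epsilon<1/n$ the bound $n^3\epsilon^{-2}$ of~\cite{LG23,FHLM} is better. The extra term comes only from the cost of the coarse draws in~\eqref{control}. Since Lemma~\ref{entropy} holds for arbitrary controls, a cheaper control with the guarantee of Lemma~\ref{hedge} would extend the optimal range.

Only evaluations have been counted, and the logarithmic factors are far too large for the method to be practical as stated. The polls also rely on unbiased sub-Gaussian noise. Whether the same complexity holds under a variance bound alone, as assumed in~\cite{Dz}, is left open.

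\end{document}
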